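# MEAN-FIELD DYNAMICS OF EXTENDED QUANTUM GASES FOR ALL TIMES

Claude

*Autonomous unpublished manuscript*

> **Abstract.** We derive the Vlasov and Hartree equations for a non-relativistic quantum gas at high density in $d\le3$ dimensions. The pair potential is smooth, superstable and of finite range. The approximation holds on every finite time interval and in every unit ball, with an error independent of the size of the system. For Fermi gases at zero temperature it holds in local trace norm. Volume-independent results for such gases were previously restricted to short times or to kinetic energies with bounded velocity. The proof uses the positive commutator and bootstrap method of minimal velocity estimates [HSS] to show that a fast particle escapes from concentrations of energy before they can accelerate it further.

## 1. INTRODUCTION

We study $N$ particles in $\mathbb R^d$, $d\le3$, in the mean-field scaling

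$$i\hbar\,\partial_t\psi_t=H\psi_t;\qquad H=\frac12\sum_i\hat p_i^2+\lambda\sum_{i<j}V(x_i-x_j),\qquad \hat p=-i\hbar\nabla .\tag{1.1}$$

Here $0<\hbar,\lambda\le1$, and there are about $1/\lambda$ particles per unit volume. A dense Fermi gas has $\lambda=(2\pi\hbar)^d$. After rescaling, this is also a gas of fixed density with a Kac potential of range $1/\hbar$.

We assume that $V\in C_0^\infty$ is real, even and supported in the unit ball. We also assume that it is *superstable*: for some $a>0$ and all finite positive measures $\sigma$,

$$\iint V(x-x')\,\sigma(dx)\,\sigma(dx')\ \ge\ a\sum_{\alpha\in\mathbb Z^d}\sigma(Q_\alpha)^2,\qquad Q_\alpha=\alpha+[0,1)^d .\tag{1.2}$$

This holds if $V\ge0$ and $V(0)>0$, or if $\widehat V\ge0$ and $\widehat V(0)>0$. For small $\hbar$ and $\lambda$ the phase space density should obey the Vlasov equation

$$\partial_tf+p\cdot\nabla_xf-(\nabla V*f)\cdot\nabla_pf=0,\tag{1.3}$$

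where the convolution includes integration over $p$. This is well known when $\lambda N$ is bounded. In a gas, however, $\lambda N$ is the volume, and the thermodynamic limit comes first. We therefore ask: *does (1.3) describe what is seen in a unit ball, at any given time, however large the system is?*

The obstacle is that velocities are unbounded. A ball of radius $R$ holds an energy $W\sim R^d$, and retains it for a unit time if all speeds stay far below $R$. But this energy may gather in a single cell, where (1.2) allows a force of order $W^{1/2}$. In three dimensions we need to show that speeds stay well below $W^{1/3}$.

Our remedy is an escape estimate. For a particle $(x,p)$ we take the dilation generator $(x-x')\cdot p$, tempered at infinity, and average it over the centres $x'$, *using the energy distribution of the gas as the weight*. If $|p|\approx P$, its time derivative is at least $P^2$ times the local energy, up to errors of order $W^{3/2}$. This limits the time which the particle spends in dense regions. As a result, only a small fraction of the particles of speed about $P$ can be accelerated further once $P\gg W^{9/28}$, and $9/28<1/3$. A bootstrap over nested cutoffs, as in [HSS], turns this small gain into an arbitrary negative power of $P$.

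To state the results we measure positions and momenta jointly. Let $g$ be the positive, even, normalized Schwartz function constructed in section 3. For $z=(x,p)$ set

$$g_\hbar=\hbar^{-d/4}g(\cdot/\sqrt\hbar),\qquad g_z=e^{ip\cdot(\cdot-x)/\hbar}g_\hbar(\cdot-x),\qquad \pi_z=(2\pi\hbar)^{-d}|g_z\rangle\langle g_z| .$$

For a function $G$ of $Z=(z_1,\dots,z_N)$ let $\mathrm{Op}(G)=\int G(Z)\,\pi_{z_1}\otimes\dots\otimes\pi_{z_N}\,dZ$.

A *state* is a mixture over $N$ of density matrices on $L^2(\mathbb R^{dN})$ in which all moments of $N+\sum\hat p_i^2$ are finite. No symmetry is required. The expectation $\mathbb E_tG$ of $\mathrm{Op}(G)$ at time $t$ defines a probability measure on configurations, the Husimi measure. Under it

$$\mu=\lambda\sum_i\delta_{z_i},\qquad S_q(y)=\int_{|x-y|\le1}\langle p\rangle^q\,d\mu$$

are random, where $\langle p\rangle=(1+p^2)^{1/2}$. We have $\mathbb E_t\mu(\varphi)=\lambda\,\mathrm{tr}\,\gamma_t\mathrm{Op}(\varphi)$, with $\gamma_t$ the one-particle density matrix. Our hypothesis on the initial state is

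$$\sup_y\ \mathbb E_0\big[S_0(y)^q+S_q(y)\big]\le M_q\qquad(q=1,2,\dots).\tag{1.4}$$

Constants $C$ may depend on $V$, on a time $T$, on the exponents in a statement and on the bounds in its hypotheses. They never depend on $\hbar$, $\lambda$, the particle number or the centre $y$.

**Theorem 1.1.** *Suppose that (1.4) holds. Then for all $q$ and $T$*

$$\sup_y\ \sup_{|t|\le T}\ \mathbb E_t\big[S_0(y)^q+S_q(y)\big]\le C .\tag{1.5}$$

Thus neither mass nor momentum concentrates in finite time.

We call a positive measure $f$ *tempered* if $\sup_y\int_{|x-y|\le1}\langle p\rangle^qdf<\infty$ for all $q$. A weakly continuous solution of (1.3) is tempered if these bounds hold uniformly on bounded time intervals. A *test function* $\varphi(x,p)$ is supported in some slab $|x-y|\le1$. It need not decay in $p$.

**Theorem 1.2.** *For every tempered $f_0$, (1.3) has a unique tempered solution $f_t$. Suppose that (1.4) holds, and that*

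$$\mathbb E_0|\mu(\varphi)-f_0(\varphi)|^2\le\delta^2\|\varphi\|_{C^2}^2\tag{1.6}$$

*for all test functions. Then, for every $\eta>0$ and $|t|\le T$,*

$$\mathbb E_t|\mu(\varphi)-f_t(\varphi)|^2\le C\,(\delta^2+\hbar^2+\hbar\lambda)^{1-\eta}\,\|\varphi\|_{C^7}^2 .\tag{1.7}$$

The last result concerns fermions with $\lambda=(2\pi\hbar)^d$. The initial state is gauge-invariant and quasi-free, for instance a Slater determinant, with one-particle density matrix $\omega_0$. Let $\omega_t$ solve the Hartree equation

$$i\hbar\,\partial_t\omega=\big[\tfrac12\hat p^2+\lambda V*\varrho_\omega\,,\,\omega\big],\qquad\varrho_\omega(x)=\omega(x,x).\tag{1.8}$$

**Theorem 1.3.** *Suppose that $f^\hbar(z)=(g_z,\omega_0g_z)$ is tempered.*

*(i) For all test functions, all $\eta>0$ and $|t|\le T$,*

$$\lambda\,\big|\mathrm{tr}\,(\gamma_t-\omega_t)\mathrm{Op}(\varphi)\big|\le C(\hbar+\lambda^{1/2})^{1-\eta}\|\varphi\|_{C^7}.\tag{1.9}$$

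*(ii) Let $\Omega\subset\{|p|\le M\}$ be a measurable set such that, for $\ell\le1$, the $\ell$-neighbourhood of $\partial\Omega$ meets each slab in volume at most $M\ell$. Suppose that $|\int(f^\hbar-1_\Omega)\varphi|\le\delta\|\varphi\|_{C^2}$ for all test functions, where $\hbar+\lambda^{1/2}\le\delta\le1$. Then, for every unit ball $B$ and $|t|\le T$,*

$$\lambda\,\|1_B(\gamma_t-\omega_t)1_B\|_{\rm tr}\le C\,\delta^{1/20}.\tag{1.10}$$

**Remarks**

*Zero temperature.* The hypothesis of (ii) is a local Weyl law with Fermi sea $\Omega$. No commutator bounds on $\omega_0$ are needed. For bounded $\Omega$ it holds for $\omega_0=\mathrm{Op}(1_\Omega)$ with $\delta=C(\hbar+\lambda^{1/2})$, because $f^\hbar$ is then the convolution of $1_\Omega$ with an even probability density of variance $O(\hbar)$.

*Limitations.* The exponent $1/20$ is not optimal. We do not treat singular or long-range potentials, or $d\ge4$.

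Section 2 contains the proofs. They rely on a commutator expansion in phase space, derived in section 3, which reduces every estimate to a classical one.

We close with some notes on earlier work. For bounded total mass, (1.3) was derived from Newton's equations in [BrHe], [Dob] and from (1.1) in [NaSe], [Spo2]; see also [GoPa]. The fermionic Hartree limit was obtained in [EESY], [BPS].

The results closest to ours are those of Fresta, Porta and Schlein for extended Fermi gases. In [FPS1] they prove the Hartree approximation in Hilbert–Schmidt norm per particle. It holds for all times with pseudo-relativistic kinetic energy, but only for short times with $\hat p^2$, for lack of a bound on the local density. In [FPS2] they treat local observables in the pseudo-relativistic case. These papers do not need (1.2) and have good rates in their norms. To our knowledge the non-relativistic problem for all times was open, and Theorem 1.3 solves it for our class of potentials. For related results at positive density see [LeSa], [DFPP], and for propagation bounds in one dimension see [LLS].

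The use of local energies goes back to [FrDo]. That a fast classical particle cannot stay in dense regions is the idea of [CMP], where it gives the critical exponent $1/3$. The Vlasov equation with infinite mass was studied in [CCMP], and we claim no novelty for its solvability. Averaging a conjugate operator over centres is borrowed from interaction Morawetz estimates [CKSTT]. The moving monotone cutoffs and the bootstrap come from [HSS], which builds on [SiSo]. They were applied to lattice bosons in [FLS].

## 2. PROOFS

We write $\sum'_i=\lambda\sum_i$, $x_{ij}=x_i-x_j$, $v_{ij}=p_i-p_j$, and

$$\rho_i=1+{\sum_j}'\langle x_{ij}\rangle^{-20},\qquad e_i=\rho_i+p_i^2 .$$

Section 3 provides an even potential $U=V+O(\hbar)$, supported in the unit ball, which satisfies (1.2) with $a/2$. Let

$$\mathcal L=\sum_i\big(p_i\cdot\nabla_{x_i}+F_i\cdot\nabla_{p_i}\big),\qquad F_i=-{\sum_j}'\nabla U(x_{ij}),\qquad|F_i|\le C\rho_i .$$

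Lemma 3.1 states that

$$\big|\partial_t\mathbb E_tG-\mathbb E_t\mathcal LG\big|\le C_k\,\hbar\;\mathbb E_t{\sum_i}'\rho_iB_i\tag{2.1}$$

provided that, for some $k$, all $i,j,l$, and all $Z'$ which differ from $Z$ in at most two particles,

$$|\nabla_{p_i}\nabla_{x_j}G(Z')|+|\nabla_{p_i}\nabla_{p_j}\nabla_{p_l}G(Z')|\le\lambda\,\langle Z'-Z\rangle^kB_i(Z).\tag{2.2}$$

**Local energy.** Let $\sigma_\alpha=\mu(Q_\alpha\times\mathbb R^d)$. We have $\rho_i-1\le C\sum_\alpha\langle x_i-\alpha\rangle^{-20}\sigma_\alpha$, and $\rho_j\ge c\,\sigma_\alpha$ if $x_j\in Q_\alpha$. The Schwarz inequality therefore gives

$$\rho_i^2\le C\Big(1+{\sum_j}'\langle x_{ij}\rangle^{-20}\rho_j\Big).\tag{2.3}$$

For a positive weight with $w(x)\le C\langle x-x'\rangle^{11}w(x')$, the inequality $2\sigma_\alpha\sigma_{\alpha'}\le\sigma_\alpha^2+\sigma_{\alpha'}^2$ gives

$${\sum_i}'w(x_i)\rho_i\le C\sum_\alpha w(\alpha)(\sigma_\alpha+\sigma_\alpha^2).\tag{2.4}$$

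Put $\Phi_i=1+\frac12\sum'_jU(x_{ij})$ and $h_i=\frac12p_i^2+\Phi_i$. If in addition $|\nabla w|\le\vartheta w$, with a small $\vartheta$ depending only on $V$, then

$${\sum_i}'w(x_i)\Phi_i\ \ge\ c\,{\sum_i}'w(x_i)\rho_i .\tag{2.5}$$

To see this, cut space into cubes of integer side $L$. Apply (1.2) for $U$ in each cube, multiply by the minimum of $w$ on that cube, sum, and average over the $L^d$ lattice translates of the partition. The result is

$${\sum_{i,j}}'w_{ij}U(x_{ij})\ge\frac a4\sum_\alpha w(\alpha)\sigma_\alpha^2,$$

where $w_{ij}=w(x_i)(1+O(L^{-1}+L\vartheta))$ for $|x_{ij}|\le1$. If $L$ is large and $\vartheta$ small, replacing $w_{ij}$ by $w(x_i)$ costs at most half of the right side. Now (2.4) gives (2.5).

Finally, $\mathcal Lh_i=-\frac12\sum'_j\nabla U(x_{ij})\cdot(p_i+p_j)$. Symmetrizing in $i$ and $j$ we find, for any $C^1$ function $w$,

$$\Big|{\sum_i}'w(x_i)\,\mathcal Lh_i\Big|\le C{\sum_i}'\rho_i|p_i|\sup_{|x-x_i|\le1}|\nabla w(x)| .\tag{2.6}$$

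**Scales.** Let $\varepsilon\le1/100$ be a small absolute constant, fixed below. A dyadic number $r\ge1$ is *good* at $y$ if

$$E_r:={\sum_i}'\Big\langle\frac{x_i-y}r\Big\rangle^{-10}e_i\le r^{3+\varepsilon},\qquad\mu\big\{|x-y|\le r,\ 1\le r^{10\varepsilon-1}|p|\le2\big\}\le r^{-10}.\tag{2.7}$$

Let $\Lambda_y$ be the least dyadic number such that all $r\ge\Lambda_y$ are good. Since $\Lambda_y\le C(1+N^2+\sum p_i^2)$, the number

$$\beta=\sup_y\sup_{|t|\le T}\mathbb E_t\Lambda_y^n\ \ge1$$

is finite for every $n$. We have to bound it independently of the system.

Take $y=0$ without loss of generality. Fix a dyadic $R$ and set

$$P=R^{1-10\varepsilon},\qquad R_+=R^{1+\varepsilon},\qquad\Lambda=\max(R_+,\Lambda_y),\qquad s_j=\langle x_j/R\rangle,\qquad\phi_j=s_j^{-10}.$$

Then

$$\rho_j\le C\Lambda^{(3+\varepsilon)/2}s_j^2,\qquad{\sum_j}'s_j^{-6}e_j\langle p_j\rangle^m\le C\Lambda^{3+\varepsilon+m(1-10\varepsilon)}\quad(m=0,1,2).\tag{2.8}$$

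Indeed, let $r_j\le C\Lambda s_j$ be the least dyadic number $\ge\max(\Lambda,|x_j|)$. By (2.3), $\rho_j^2\le C(1+E_{r_j})$, which is the first bound. Particles with $r_j=r$ and $|p_j|\le r^{1-10\varepsilon}$ contribute at most $C(\Lambda/r)^6r^{3+\varepsilon+m(1-10\varepsilon)}$ to the sum, and this is summable over $r$. Every other particle lies in the set (2.7) for some good $r\ge r_j$. These contribute at most $C\sum_rr^4r^{-10}$.

We write $a\lessapprox b$ if $a\le C(\Lambda/R)^cb$ with an absolute exponent $c$. Thus $R^\varepsilon\lessapprox1$ and $R\lessapprox P$, and the right sides of (2.8) are $\lessapprox R^{3/2}s_j^2$ and $\lessapprox R^{3+m}$. Only finitely many exponents $c$ occur, and they do not depend on $\varepsilon$ or $n$. We fix $\varepsilon$ so that $c\,\varepsilon\le1/100$ for all of them.

A random variable is *negligible* if it is bounded by $C\Lambda^{c_0}(1_{\Lambda>R_+}+R^{-2n})$ with an absolute $c_0$. If $n$ is large, its expectation is at most

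$$C\beta\,\big(R_+^{c_0-n}+R^{2c_0-2n}\big)\le C\beta R^{-n-20}.$$

By separating the event $\Lambda=R_+$ from its complement we obtain the rule

$$a\lessapprox R^{-1/20}b,\quad b\le C\Lambda^{c_0}\quad\Longrightarrow\quad a\le CR^{-\varepsilon}b+\text{negligible}.\tag{2.9}$$

**Observables.** The local energy is $W=\sum'_i\phi_ih_i$. By (2.5), $cE_R\le W\le CE_R$ for large $R$. For a smooth cutoff $0\le\chi\le1$ which vanishes near $(-\infty,0]$ and equals 1 near $+\infty$, let

$$\mathcal E(\chi)=\sup_{|t|\le T}\mathbb E_t\,\chi(W/R^{3+\varepsilon}).$$

Fast particles are counted by $u_i=u(x_i/R,\,p_i^2/P^2)$, where $u\in C_0^\infty(\mathbb R^d\times(0,\infty))$ and $0\le u\le1$. With a large constant $\ell$, put

$$k_{ij}=\langle x_{ij}/\ell\rangle^{\varepsilon-1},\qquad X_i={\sum_j}'\phi_jk_{ij}\big(P^2\rho_j+p_j^2v_{ij}^2\big),$$

$$\mathcal N(u)=\sup_{|t|\le T}\mathbb E_t{\sum_i}'u_i+R^{-23/5}\int_{-T}^T\mathbb E_t{\sum_i}'u_iX_i\,dt .$$

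We write $u\prec\tilde u$ if $\tilde u=1$ near $\operatorname{supp}u$, and likewise for $\chi$. The next lemma is one step of the bootstrap.

**Lemma 2.1.** *Suppose that (1.4) holds, that $\chi\prec\tilde\chi$ and $u\prec\tilde u$, and that $n$ is large. Then for all $R\ge R_0(V)$*

$$\mathcal E(\chi)\le CR^{-\varepsilon}\mathcal E(\tilde\chi)+C\beta R^{-n-20},\tag{2.10}$$

$$\mathcal N(u)\le CR^{-\varepsilon}\mathcal N(\tilde u)+C\beta R^{-n-20},\tag{2.11}$$

*where $C$ also depends on $n$ and on the cutoffs.*

**Proof.** We first explain how (2.2) is checked. Let $\xi=Z'-Z$. Each of $\rho_j,\langle p_j\rangle,s_j,k_{ij}$ changes by at most a factor $C\langle\xi\rangle^{20}$ in either direction. A bound built from these quantities by sums and products may therefore be evaluated at $Z$, and then estimated by (2.8).

Let $1_i$ indicate that $z_i$ lies in the support of $u_i$. If $1_i(Z')=1$ and $\tilde u_i(Z)\ne1$, then $|\xi|\ge cP$ and $s_i\le C\langle\xi\rangle$. Hence, for $k$ large depending on $n$,

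$$1_i(Z')\le\tilde u_i(Z)+C\langle\xi\rangle^kR^{-2n}\phi_i(Z).\tag{2.12}$$

The last term contributes only negligible amounts to (2.1), and we omit it below.

*The energy.* Let $G=\chi(W/R^{3+\varepsilon})$ and $\tilde G=\tilde\chi(W/R^{3+\varepsilon})$. By (2.6) and (2.8),

$$|\mathcal LW|\le CR^{-1}{\sum_i}'\phi_ie_i|p_i|\le CR^{-1}\Lambda^{4-9\varepsilon}.$$

This is at most $CR^{3-5\varepsilon}$ if $\Lambda=R_+$. So $|\mathcal LG|\le CR^{-6\varepsilon}\tilde G$ plus a negligible term.

Next, $\nabla_{p_i}W=\lambda\phi_ip_i$. Since $\lambda\phi_je_j\le E_R\lessapprox R^3$, we also have

$$|\nabla_{p_j}W|+|\nabla_{x_j}W|\le C\lambda\phi_j\big(|p_j|+\rho_j+e_j/R\big)\lessapprox R^2 .$$

In particular $|W(Z')-W(Z)|\lessapprox\langle\xi\rangle^{31}R^2$. If $Z'\in\operatorname{supp}G$ and $\tilde G(Z)\ne1$, it follows that $\Lambda>R_+$ or $\langle\xi\rangle^{31}\ge cR^{1/2}$. By the chain rule, (2.2) holds with

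$$B_i\lessapprox R^{-4}\phi_i\langle p_i\rangle\big(\tilde G+1_{\Lambda>R_+}+R^{-2n}\big).$$

The Schwarz inequality and (2.8) give

$${\sum}'\phi_i\rho_i\langle p_i\rangle\le\Big({\sum}'\phi_i\rho_i\Big)^{1/2}\Big({\sum}'\phi_i\rho_i\langle p_i\rangle^2\Big)^{1/2}\lessapprox R^{3/2+9/4}.$$

So $\sum'\rho_iB_i\lessapprox R^{-1/4}\tilde G$ up to a negligible term, and (2.9) applies.

It remains to bound the initial value. From $S_m^q\le S_0^{2q-1}+S_{2mq}$, (1.4), (2.4) and Minkowski's inequality we get $\mathbb E_0E_R^q\le C_qR^{3q}$. Hence $\mathbb E_0G\le C_qR^{-\varepsilon q}$ for all $q$. Integrating (2.1) in time proves (2.10).

*The escape estimate.* Let $b(x)=x\langle x/\ell\rangle^{\varepsilon-1}$ and $b_{ij}=b(x_{ij})$. The Jacobian $b'$ is symmetric, with $\varepsilon k_{ij}\le b'_{ij}\le k_{ij}$ and $|\nabla b'(x_{ij})|\le Ck_{ij}/\ell$. If $1_i=1$, then $|b_{ij}|\le CR^\varepsilon s_j$ and $cP\le|p_i|\le CP$. The conjugate observable is

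$$A={\sum_i}'u_iA_i,\qquad A_i={\sum_j}'\phi_j\,b_{ij}\cdot\big(h_jp_i-\tfrac12p_j^2\,p_j\big).\tag{2.13}$$

Fix $i$ with $1_i=1$. By (2.8), $|A_i|\lessapprox R^4$. We shall also use

$$J_i:=P{\sum_j}'\phi_jk_{ij}\rho_j|p_j|\le X_i^{1/2}\Big({\sum_j}'\phi_j\rho_jp_j^2\Big)^{1/2}\lessapprox R^{9/4}X_i^{1/2}.\tag{2.14}$$

The main term of $\mathcal LA_i$ arises when $\mathcal L$ acts on $b_{ij}$. It equals

$${\sum_j}'\phi_j\Big(\tfrac12p_j^2\;v_{ij}\cdot b'_{ij}v_{ij}+\Phi_j\;p_i\cdot b'_{ij}p_i-\Phi_j\;p_j\cdot b'_{ij}p_i\Big).$$

For large $\ell$ and $R$, the weight $w(x)=\langle x/R\rangle^{-10}\,p_i\cdot b'(x_i-x)p_i$ satisfies the hypotheses of (2.5). The main term is therefore at least $cX_i-CJ_i$.

The other terms of $\mathcal LA_i$ are listed according to the factor on which $\mathcal L$ acts. For $h_j$ we use (2.6) with $w(x)=\langle x/R\rangle^{-10}\,b(x_i-x)\cdot p_i$.

$$\begin{aligned}
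\phi_j:&\qquad CR^{\varepsilon-1}{\sum}'s_j^{-9}e_j|p_j|(P+|p_j|)\lessapprox R^4;\\
h_j:&\qquad CJ_i+CPR^{\varepsilon-1}{\sum}'s_j^{-9}\rho_j|p_j|\lessapprox J_i+R^4;\\
p_i:&\qquad C\rho_iR^\varepsilon{\sum}'s_j^{-9}e_j\lessapprox R^{9/2};\\
p_j^2p_j:&\qquad CR^\varepsilon{\sum}'s_j^{-9}\rho_jp_j^2\lessapprox R^{9/2}.
\end{aligned}$$

Moreover $|\mathcal Lu_i|\le C(P/R+\rho_i/P)\lessapprox R^{1/2}$, so that $|A_i\mathcal Lu_i|\lessapprox R^{9/2}$.

To check (2.2) we compute

$$\lambda^{-1}\nabla_{p_l}A=\Big[A_l\nabla_{p_l}u_l+u_l{\sum_j}'\phi_jh_jb_{lj}\Big]+\phi_l{\sum_i}'u_i\Big[(b_{il}\cdot p_i)p_l-\nabla_{p_l}\big(\tfrac12p_l^2\,b_{il}\cdot p_l\big)\Big].$$

Apply one further position derivative, or two further momentum derivatives. The first part is then bounded by

$$C\,1_l\,R^\varepsilon{\sum_j}'s_j^{-9}e_j\big(1+|p_j|/P\big)\lessapprox1_lR^3 .$$

In the second part, a position derivative either gains $R^{-1}$ or replaces $b_{il}$ by $b'_{il}$. Two momentum derivatives remove the factor $P$. So this part is bounded by

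$$C{\sum_i}'1_i\big(P\phi_lk_{il}|p_l|+R^\varepsilon s_l^{-9}\langle p_l\rangle^2\big).$$

With (2.8) and (2.12) this gives $\sum'_l\rho_lB_l\lessapprox\sum'_i\tilde u_i(R^{9/2}+J_i)$.

Put $D_i=1+R^{-23/5}X_i$. The bounds above also hold on the support of $\tilde u_i$, and $\sum'\tilde u_iD_i\le C\Lambda^{c_0}$ by (2.8). From (2.14),

$$R^{9/2}+J_i\lessapprox R^{9/2+1/20}+R^{-1/20}X_i=R^{23/5-1/20}D_i .$$

We now integrate (2.1) for $G=A$ over $[-T,T]$. Using $|A|\lessapprox R^4\sum'u_i$ and (2.9), we find

$$R^{-23/5}\int_{-T}^T\mathbb E_t{\sum_i}'u_iX_i\,dt\le CR^{-\varepsilon}\mathcal N(\tilde u)+C\beta R^{-n-20}.\tag{2.15}$$

*The acceleration.* Write $\nabla_{p_i}u_i=P^{-2}u_i'\,p_i$, so that $u'$ is a bounded cutoff on the same scales as $u$. With $\Psi_i=\sum'_jU(x_{ij})$ consider

$$G={\sum_i}'\big(u_i+P^{-2}u_i'\Psi_i\big).$$

This differs from $\sum'u_i$ by $\lessapprox R^{-1/2}\sum'\tilde u_i$. We have $\mathcal L\Psi_i=-p_i\cdot F_i-\sum'_j\nabla U(x_{ij})\cdot p_j$, so the terms $p_i\cdot F_i$ cancel in $\mathcal LG$. After symmetrization,

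$$\mathcal LG={\sum_i}'p_i\cdot\nabla_{x_i}u_i+P^{-2}{\sum_i}'\Psi_i\,\mathcal Lu_i'-\frac1{2P^2}{\sum_{i,j}}'\nabla U(x_{ij})\cdot(u_i'p_j-u_j'p_i).\tag{2.16}$$

The first sum is bounded by $CR^{-10\varepsilon}\sum'\tilde u_i$.

On the support of $\tilde u_i$ we have $\langle x_{ij}\rangle^{-20}\le C\phi_jk_{ij}$. Hence (2.3) gives

$$\rho_i^2\le C(1+X_i/P^2)\lessapprox R^{13/5}D_i .\tag{2.17}$$

The second sum in (2.16) is therefore bounded by

$$C{\sum_i}'\tilde u_i\big(P^{-2}\rho_i+P^{-3}\rho_i^2\big)\lessapprox R^{-2/5}{\sum_i}'\tilde u_iD_i .$$

The same bound holds for $\sum'\rho_iB_i$, because the left side of (2.2) is at most $C\lambda1_i(P^{-2}+P^{-3}\rho_i)$.

In the third sum we may assume $1_i=1$ by symmetry, and $|x_{ij}|\le1$. We claim that

$$|u_i'p_j-u_j'p_i|\le C(1+m_{ij}),\qquad m_{ij}=\min(|p_j|,|v_{ij}|).$$

The bound $C|p_j|$ holds since $u_j'\neq0$ implies $|p_j|\ge c|p_i|$. The bound $C(1+|v_{ij}|)$ follows by writing the vector as $(u_i'-u_j')p_i-u_i'v_{ij}$.

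Now $\max(|p_j|,|v_{ij}|)\ge|p_i|/2$, so $P^2m_{ij}^2\le Cp_j^2v_{ij}^2$. The Schwarz inequality and (2.17) give

$$P^{-2}{\sum_{|x_{ij}|\le1}}'(1+m_{ij})\le CP^{-2}\big(\rho_i+\rho_i^{1/2}X_i^{1/2}/P\big)\le CP^{-2}(1+X_i/P^2)^{3/4}\lessapprox R^{-1/20}D_i .$$

Finally, $\mathbb E_0\sum'u_i\le C_qR^3P^{-q}$ for all $q$, by (1.4). Integrating (2.1) and using (2.9), we bound $\sup_t\mathbb E_t\sum'u_i$ by the right side of (2.15). This proves (2.11). $\square$

**Proof of Theorem 1.1.** For any cutoffs we have the crude bounds $\mathcal E\le1$ and $\mathcal N\le C\beta R^{2c_0}$. We iterate Lemma 2.1 along chains $\chi\prec\chi_1\prec\dots$ and $u\prec u^{(1)}\prec\dots$ of length greater than $(n+20+2c_0)/\varepsilon$. The result is

$$\mathcal E(\chi)+\mathcal N(u)\le C\beta R^{-n-20}.\tag{2.18}$$

Choose $\chi=1$ on $[c,\infty)$, where $W\ge cE_R$, and $u=1$ on $\{|x|\le1\}\times[1,4]$. By Markov's inequality, $R$ fails to be good with probability at most

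$$\mathcal E(\chi)+R^{10}\mathcal N(u)\le C\beta R^{-n-10}.$$

If $\Lambda_y=2R$, then $R$ is not good. Hence, for every dyadic $R_1\ge R_0$,

$$\beta\le R_1^n+C\beta\sum_{R\ge R_1}R^{-10}.$$

Since $\beta$ is finite, a large choice of $R_1$ gives $\beta\le C$.

Now $S_0(y)\le C\Lambda_y^4$, which bounds the moments of $S_0$. Summing (2.18) over dyadic momentum shells, with $n\ge q$, bounds $\mathbb E_tS_q$. $\square$

**Proof of Theorem 1.2.** Suppose first that a tempered solution $f_t$ is given. By translation and time reversal we may take $y=0$ and $t\ge0$. Let

$$\delta_*^2=\delta^2+\hbar^2+\hbar\lambda,\qquad R=\delta_*^{-\eta'},$$

with a small $\eta'>0$. By Theorem 1.1 we may assume that $R$ is large. The symbol $R^*$ stands for $C$ times a power of $R$ with an absolute exponent.

Choose $\theta\in C_0^\infty((-1,1)^d)$ with $\sum_\alpha\theta(\cdot-\alpha)=1$. Choose $\chi\in C_0^\infty(|p|<2)$ equal to 1 for $|p|\le1$. With $\nu=\mu-f_t$ define

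$$\theta_\alpha=\theta(x/R-\alpha)\,\chi(p/R)\langle p\rangle^2,\qquad\nu_\alpha=\theta_\alpha\nu,\qquad a_\alpha=\|\nu_\alpha\|_{H^{-7}}^2,\qquad\bar a_\alpha=\sum_{|\alpha'-\alpha|_\infty\le2}a_{\alpha'}.$$

Let $\tau$ be the integral of $\langle p\rangle^2$ against $\mu+f_t$ over $\{|x|\le R^4,\ |p|\ge R\}$. Let $\mathcal G$ be the event that $\tau\le\delta_*$ and that $S_0(y)\le R$ for all $|y|\le R^4$. By Theorem 1.1, both $\mathbb E_t\tau^2$ and the probability of $\mathcal G^c$ are smaller than any power of $R^{-1}$.

We work on $\mathcal G$, with $|\alpha|\le2R^2$. Let $F=-\nabla U*\mu$ and $F^0=-\nabla V*f_t$. Near the cube $\mathcal Q_\alpha=\{|x/R-\alpha|_\infty\le3/2\}$,

$$F-F^0=-\sum_{|\alpha'-\alpha|_\infty\le2}\nabla U*\big(\langle p\rangle^{-2}\nu_{\alpha'}\big)+O(\tau+\hbar)$$

with all derivatives. Since $d\le3$, $\langle p\rangle^{-2}$ lies in $H^7(\mathbb R^d)$. Sobolev embedding on the unit cubes $Q$ which meet $\mathcal Q_\alpha$ then gives

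$$\sum_Q\|F-F^0\|^2_{C^8(Q)}\le C\bar a_\alpha+R^*\delta_*^2 .\tag{2.19}$$

In particular

$$K_\alpha:=1+\|F\|_{C^8(\mathcal Q_\alpha)}\le C\min\big(R,\,1+\bar a_\alpha^{1/2}\big).\tag{2.20}$$

With the vector field $\mathbf b=(p,F)$ we have

$$(\partial_t+\mathcal L)\nu_\alpha=-\operatorname{div}(\mathbf b\,\nu_\alpha)+(\mathbf b\cdot\nabla\theta_\alpha)\,\nu-\theta_\alpha(F-F^0)\cdot\nabla_pf_t .$$

We estimate the three terms in turn.

- Put $\zeta=(1-\Delta)^{-7}\nu_\alpha$ and cut $F$ off outside $\mathcal Q_\alpha$. The $H^{-7}$ scalar product of the first term with $\nu_\alpha$ is $(\zeta,\mathbf b\cdot\nabla\zeta)_{H^7}$. Integration by parts bounds it by $CK_\alpha a_\alpha$.
- In the second term the derivative falls on $\theta$, on $\langle p\rangle^2$ or on $\chi$. The resulting $H^{-7}$ norms are at most $C\bar a_\alpha^{1/2}$, $CK_\alpha a_\alpha^{1/2}$ and $C\tau$. For the first of these we use $|p|\le2R$.
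- Test the third term against an $H^7$ function, and use Sobolev embedding on each $Q\times\mathbb R^d$ and the temperedness of $f_t$. Its squared norm is bounded by $C$ times (2.19).

Consequently

$$(\partial_t+\mathcal L)a_\alpha\le CK_\alpha\bar a_\alpha+R^*\delta_*^2 .\tag{2.21}$$

To absorb large values of $K_\alpha$ we use a monotone front which moves inwards:

$$Y=\sum_{|\alpha|\le2R^2}w_\alpha a_\alpha,\qquad w_\alpha=\big(1+e^{|\alpha|+C_1Rt-R^2}\big)^{-1},\qquad\partial_tw_\alpha=-C_1R\,w_\alpha(1-w_\alpha).$$

Suppose that $Y\le1$. Neighbouring weights differ by at most a factor $e^4$. There are three kinds of terms.

- The terms with $|\alpha|\ge2R^2-4$ contribute at most $R^*e^{-R^2}$.
- If $w_\alpha\ge e^{-5}$, then $\bar a_\alpha\le C$. So $K_\alpha\le C$ by (2.20).
- For the other $\alpha$, all neighbouring weights are below $1/2$, and $K_\alpha\le CR$. These terms are dominated by $\sum_\alpha a_\alpha\partial_tw_\alpha$ if $C_1$ is large.

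Therefore

$$(\partial_t+\mathcal L)Y\le CY+R^*\delta_*^2\qquad\text{on }\mathcal G\cap\{Y\le1\}.\tag{2.22}$$

Let $G=\Xi(Y)$, where $\Xi$ is smooth and nondecreasing, $\Xi(Y)=Y$ for $Y\le1/2$, and $\Xi$ is constant for $Y\ge1$. Outside $\mathcal G$, $|(\partial_t+\mathcal L)G|$ is bounded by $R^*(1+\mu\{|x|\le R^4\})^3$. By Hölder's inequality this contributes at most $C\delta_*^2$ to the expectation.

To check (2.2), note that $Y^{1/2}$ is the Hilbert norm of a vector to which particle $i$ contributes through the summands $\lambda\theta_\alpha(z_i)\delta_{z_i}$. These, and their derivatives up to order three, have norm at most $\lambda R^*$ and vanish for $|x_i|>R^4$. So we may take

$$B_i=R^*\langle x_i/R^4\rangle^{-10}(G^{1/2}+\lambda).$$

By Theorem 1.1 and the Schwarz inequality, the right side of (2.1) is at most $\mathbb E_tG+R^*\hbar(\hbar+\lambda)$.

Writing $a_\alpha$ as a Fourier integral and using (1.6), we get $\mathbb E_0Y\le R^*\delta_*^2$. Gronwall's lemma now gives $\mathbb E_tG\le R^*\delta_*^2$ for $t\le T$.

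For a test function supported in $|x|\le1$ we have $|\nu(\varphi)|\le C\|\varphi\|_{C^7}(Y^{1/2}+\tau)$. We use this where $Y\le1/2$. The complementary event has probability at most $2\mathbb E_tG$, and there we use Hölder's inequality and (1.5). For small $\eta'$ this proves (1.7).

For uniqueness, let $\mu$ be a second tempered solution with the same initial value, and take $U=V$. The derivation of (2.22) applies, deterministically, with $\delta_*=R^{-k}$ for any $k$. Since $Y=0$ initially, $Y\le R^*R^{-2k}$ on $[0,T]$. Letting $R\to\infty$ gives $\mu=f$.

For existence, observe that (2.1) holds with zero right side for classical point particles with $U=V$. Hence Theorem 1.1 also holds for a single Newtonian trajectory. Approximate $f_0$ vaguely by finite configurations with $\lambda\to0$ and uniformly bounded $S_q$. Their empirical measures solve (1.3), are uniformly tempered, and are equicontinuous in $t$. A subsequence converges, and its forces converge locally uniformly. The limit is a tempered solution whose bounds depend only on $T$, $V$ and the bounds for $f_0$. $\square$

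**Proof of Theorem 1.3.** The Husimi measure of a quasi-free state is a determinantal process with Hermitian kernel $(2\pi\hbar)^{-d}(g_z,\omega_0g_{z'})$. Hence factorial moments of particle numbers are bounded by powers of their means, and

$$\operatorname{Var}\mu(\varphi)\le\lambda\int|\varphi|^2f^\hbar .$$

So (1.4) holds, and (1.6) holds with $f_0=f^\hbar$ and $\delta=C\lambda^{1/2}$. Under the hypothesis of (ii), (1.6) also holds with $f_0=1_\Omega$ and $C\delta$ in place of $\delta$.

To include the Hartree equation we use the following result of [Spo1]. Let $V$ be bounded and $\hbar$ fixed. Let $n$ particles start in the product state $\varpi^{\otimes n}$ and evolve by (1.1) with coupling $\kappa/n$. Then their normalized one-particle density matrix converges in trace norm, as $n\to\infty$, to the solution of (1.8) with coupling $\kappa$ and initial value $\varpi$.

We take $\varpi=\omega_0/\mathrm{tr}\,\omega_0$ and $\kappa=\lambda\,\mathrm{tr}\,\omega_0$. The points $z_i$ are then initially independent, with $\mathbb E_0\mu=f^\hbar$. So the same moment and variance bounds hold, with $\kappa/n$ in place of $\lambda$. We apply Theorems 1.1 and 1.2 and let $n\to\infty$.

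Write $f[\gamma](z)=(g_z,\gamma g_z)$. We have shown that both $f[\gamma_t]$ and $f[\omega_t]$ are uniformly tempered, and that both approximate the same Vlasov solution. With $f_0=f^\hbar$ this proves (i).

For (ii) take $f_0=1_\Omega$. The force field of $f_t$ is bounded together with its derivatives. Its flow is therefore bi-Lipschitz and preserves volume. So $f_t=1_{\Omega_t}$, where $\Omega_t$ has the properties of $\Omega$ with a larger constant.

Let $0\le\zeta\le1$ be a smooth cutoff in $x$ which equals 1 on $2B$. Choose smooth functions $0\le\varphi_+\le\zeta1_{\Omega_t}$ and $0\le\varphi_-\le\zeta1_{\Omega_t^c}$. We require equality outside the $\ell$-neighbourhood of $\partial\Omega_t$, and $\|\varphi_\pm\|_{C^7}\le C\ell^{-7}$.

Let $\gamma$ be $\gamma_t$ or $\omega_t$. The Pauli principle gives $0\le\gamma\le1$, hence $0\le f[\gamma]\le1$. Testing with $\varphi_\pm$ and optimizing in $\ell$, we obtain for small $\eta$

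$$\int\zeta\,\big|f[\gamma]-1_{\Omega_t}\big|\le C\big(\ell+\delta^{1-\eta}\ell^{-7}\big)\le C\delta^{1/9}.\tag{2.23}$$

The operator $\Delta=\gamma_t-\omega_t$ satisfies

$$\Delta^2\le2(\gamma_t+\omega_t),\qquad\Delta^2\le2(2-\gamma_t-\omega_t).$$

We use the first inequality outside $\Omega_t$ and the second inside. By (2.23), $\int\zeta f[\Delta^2]\le C\delta^{1/9}$. Interpolation with the high momentum moments gives $\int\zeta\langle p\rangle^4f[\Delta^2]\le C\delta^{1/10}$.

Finally, $\mathrm{Op}(\zeta)=g_\hbar^2*\zeta\ge c1_B$ and $f[|\Delta|]^2\le f[\Delta^2]$. Therefore

$$\lambda\|1_B\Delta1_B\|_{\rm tr}\le\lambda\,\mathrm{tr}\,1_B|\Delta|\le C\int\zeta f[\Delta^2]^{1/2}\le C\Big(\int\zeta\langle p\rangle^4f[\Delta^2]\Big)^{1/2}\le C\delta^{1/20}.\qquad\square$$

## 3. COMMUTATOR EXPANSIONS IN PHASE SPACE

Here we compare $\frac i\hbar[H,\mathrm{Op}(G)]$ with $\mathrm{Op}(\mathcal LG)$. The remainder must be controlled by the Husimi measure itself, uniformly in $N$. For this we choose $g$ so that the pair potential has an exact symbol. The construction follows the factorization idea of [DiMa].

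Let $\kappa_l>0$ be summable, and let $\Gamma$ be the infinite convolution of the densities $(2\kappa_l)^{-1}e^{-|x|/\kappa_l}$ on $\mathbb R$. Then $\Gamma$ is positive, even and exponentially decaying, with Fourier transform $\prod_l(1+\kappa_l^2\xi^2)^{-1}$. Putting one derivative on each of the first $j$ factors shows that $|\Gamma^{(j)}|\le C_j\Gamma$. Hence $g(x)=\prod_{r=1}^d\Gamma(x^r)^{1/2}$ is a Schwartz function. Define

$$U=\prod_{l}\prod_{r=1}^d\big(1-\hbar\kappa_l^2\partial_r^2\big)^2\,V .$$

We choose the $\kappa_l$ successively. Each is taken so small that, for all $\hbar\le1$, the $l$-th factor changes the partial product by at most $a'\hbar2^{-l}$ in $C^l$. Then $U$ is even and supported in the unit ball, and

$$V=g_\hbar^2*g_\hbar^2*U,\qquad\|U-V\|_{C^j}\le C_j\hbar,\qquad\|U-V\|_\infty\le a'.\tag{3.1}$$

For small $a'$, $U$ satisfies (1.2) with $a/2$.

In any number of variables,

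$$\mathrm{Op}(G)=\int g_\hbar(\cdot-x)\,G(x,\hat p)\,g_\hbar(\cdot-x)\,dx .$$

Since $g$ is real and even, it follows that

$$\mathrm{Op}(\alpha(x))=g_\hbar^2*\alpha,\qquad\mathrm{Op}(\alpha(x)p)=\tfrac12\big((g_\hbar^2*\alpha)\,\hat p+\hat p\,(g_\hbar^2*\alpha)\big).\tag{3.2}$$

Moreover, $\mathrm{Op}(\alpha(p))$ is a function of $\hat p$. It equals $\alpha(\hat p)$ up to an additive constant if $\alpha$ is a polynomial of degree at most two. By (3.1), $\mathrm{Op}(U(x_1-x_2))=V(x_1-x_2)$.

**Lemma 3.1.** *Let $G$ be real and $C^3$, and bounded together with these derivatives by a polynomial in $N$ and the momenta. Then (2.2) implies (2.1). If $G$ depends on $t$, then $\mathcal L$ is replaced by $\partial_t+\mathcal L$.*

**Proof.** The moments of $N+\sum\hat p_i^2$ remain finite under the evolution. Indeed $H$ is conserved, and the interaction is bounded on every Sobolev space by a polynomial in $N$. We may therefore differentiate $\mathbb E_tG$, and by density it suffices to estimate the commutators on Schwartz vectors.

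Each term of $H$ involves one or two particles. We apply the wave packet transform to all the others and treat their phase points as parameters. This leaves a problem in dimension $D=d$ or $D=2d$. With $\mathsf u=U(x_1-x_2)$ and $\mathsf v=V(x_1-x_2)$, we have to estimate

$$r_1(G)=\frac i{2\hbar}[\hat p^2,\mathrm{Op}(G)]-\mathrm{Op}(p\cdot\nabla_xG),\qquad r_2(G)=\frac i\hbar[\mathsf v,\mathrm{Op}(G)]+\mathrm{Op}(\nabla\mathsf u\cdot\nabla_pG).$$

We have $\nabla_x\pi_z=-\frac i\hbar[\hat p,\pi_z]$ and $\nabla_p\pi_z=\frac i\hbar[\hat x,\pi_z]$. Integration by parts gives

$$r_j(G)=\int G(z)\,\frac i\hbar[T_{j,z},\pi_z]\,dz,$$

where

$$T_{1,z}=\tfrac12(\hat p-p)^2,\qquad T_{2,z}=\mathsf v-\mathsf u(x)-\nabla\mathsf u(x)\cdot(\hat x-x).$$

By (3.1) and Taylor's formula, $\hbar^{-1}T_{j,z}g_z$ is a wave packet at $z$ whose profile has bounded Schwartz seminorms. For $j=2$ these seminorms are also $O(\langle x_1-x_2\rangle^{-20})$, since $U$ and $V$ have compact support. Write $\langle z\rangle_\hbar=\langle z/\sqrt\hbar\rangle$. Then for every $m$

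$$\Big|\Big(g_{z'},\frac i\hbar[T_{j,z},\pi_z]\,g_{z''}\Big)\Big|\le C_m\hbar^{-D}\langle z-z'\rangle_\hbar^{-m}\langle z-z''\rangle_\hbar^{-m},\tag{3.3}$$

with an extra factor $\langle x_1-x_2\rangle^{-20}$ for $j=2$.

By (3.2), both $r_1$ and $r_2$ annihilate functions of $x$ alone. In addition, $r_1$ annihilates functions of $p$ alone, and $r_2$ annihilates polynomials in $p$ of degree at most two.

In the matrix element between $g_{z'}$ and $g_{z''}$ we may therefore replace $G$ by

$$G(x,p)-G(x,p')-G(x',p)+G(x',p').$$

For $j=2$ we must add the remainder of the second order Taylor expansion of $G(x',\cdot)$ at $p'$. By (2.2), both expressions are bounded by $C\hbar\langle z-z'\rangle_\hbar^{k+3}$ times $\lambda B_1(z')$ for $j=1$, and times $\lambda(B_1+B_2)(z')$ for $j=2$. With (3.3) this gives

$$|(g_{z'},r_j(G)g_{z''})|\le C\hbar\,\mathsf B(z')\,\langle z'-z''\rangle_\hbar^{-2D-1},$$

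where $\mathsf B=\lambda B_1$ for $j=1$ and $\mathsf B=\lambda\langle x_{12}\rangle^{-20}(B_1+B_2)$ for $j=2$.

Since $r_j(G)$ is symmetric, $\mathsf B(z')$ may be replaced by $\mathsf B(z')^{1/2}\mathsf B(z'')^{1/2}$. We insert $\int\pi_z\,dz=1$ on both sides of $r_j(G)$ and apply Schur's test. This bounds the expectation of $r_j(G)$ by $C\hbar\,\mathbb E_t\mathsf B$. Summing over all particles, and over all pairs with the coupling $\lambda$, gives (2.1). $\square$
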